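\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vt}{\boldsymbol{\theta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ad}{Ad}
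\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title[Wasserstein cut-off for Kac's walk]{Wasserstein cut-off for Kac's walk on the rotation group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J05, 60B15; Secondary 58J35, 94A17}
\keywords{Kac's walk, cut-off phenomenon, Wasserstein distance, entropy, heat flow}

\begin{document}

\begin{abstract}
Each step of Kac's walk on $SO(n)$ is a rotation through a uniform angle in a uniformly chosen coordinate plane. Let $N=\binom n2$. We prove that after $\alpha N$ steps, $0<\alpha<1$, the Wasserstein distance from Haar measure is $n^{(1-4\alpha)/(2-2\alpha)+o(1)}$. The walk therefore has a Wasserstein cut-off at $N/4\sim n^2/8$ steps, when its law is still singular. No other way of choosing $\alpha N$ coordinate rotations achieves a better exponent. We also locate the total variation cut-off of the walk observed at any polynomial resolution. The proof shows that, until the group is filled, the recent steps can be recovered from the current position by means of the Hessian of the logarithm of the density.
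\end{abstract}

\maketitle

\section{Introduction}

Kac \cite{Kac} modelled a gas of $n$ particles by a process which, at each collision, rotates the vector of velocities in a random coordinate plane. The accumulated rotation performs a random walk on $G=SO(n)$, which Hastings \cite{Hastings} proposed as a sampler for the Haar probability measure $\nu$. Put $N=\binom n2=\dim G$. For a pair $e=\{i,j\}$ of coordinates, let $R_e(\theta)$ be the rotation through $\theta$ in their plane. We call it a \emph{gate} with \emph{edge} $e$ and \emph{angle} $\theta$. \emph{Kac's walk} is
\[
X_T=g_T\cdots g_1,\qquad g_k=R_{e_k}(\theta_k),
\]
where the edges and angles are independent and uniform. We write $\mu$ for the law of one step.

The spectral gap of the walk is known \cite{Janvresse, Maslen, CCL}, but it does not determine the mixing time, since $\mu^{*T}$ has no square integrable density. Diaconis and Saloff-Coste \cite{DSC} and Pak and Sidenko \cite{PakSidenko} gave polynomial bounds in weak metrics. Oliveira \cite{Oliveira} then showed that the Wasserstein mixing time lies between $cn^2$ and $O(n^2\log n)$. In total variation, the first polynomial bound \cite{Jiang17} was improved by Pillai and Smith \cite{PS18, PS26}, and recently to the order $n^2$ by Liu \cite{Liu} and Jiang \cite{Jiang26}. See \cite{PSV} for the mixing of a few columns.

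Cut-off is known for two simplifications of the walk. Jain and Mizgerd \cite{JM} proved it for a single column. Rosenthal \cite{Rosenthal} and Hough and Jiang \cite{HJ} proved it when the plane of rotation is uniform among all $2$-planes, and \cite{HJ} deduces a Wasserstein bound for that model. Their walk is conjugation invariant and is analyzed by character theory, which does not apply to Kac's walk.

In this article we determine the Wasserstein distance for Kac's walk itself. Give $\g=\so(n)$ the inner product $\frac12\tr(A^TB)$ and let $d$ be the associated distance on $G$. It is within constant factors of the Frobenius distance, and the diameter is of order $\sqrt n$. For $p=1,2$, let $W_p(\sigma,\sigma')$ be the infimum of $(\E\, d(X,X')^p)^{1/p}$ over couplings of $\sigma$ and $\sigma'$.

\begin{theorem}\label{thm:W}
Fix $0<\alpha<1$ and let $T\sim\alpha N$. For $p=1,2$,
\[
W_p(\mu^{*T},\nu)=n^{\frac{1-4\alpha}{2(1-\alpha)}+o(1)}.
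\]
In particular, Kac's walk has a Wasserstein cut-off at $N/4$: the distance tends to infinity if $\alpha<\frac14$ and to zero if $\alpha>\frac14$.
\end{theorem}

The total variation distance equals $1$ for all $T<N$, so the Wasserstein cut-off takes place well before the walk can mix in total variation. The theorem also shows that $o(n^2)$ steps bring the distance below any fixed fraction of the diameter, and that after $N$ steps it is smaller than every power of $n$.

Theorem \ref{thm:W} follows from a family of total variation cut-offs, one for each resolution. Let $B_t$ be Brownian motion on $G$, started at the identity and independent of the walk. Multiplication by $B_t$ blurs each of the $N$ directions by an angle of order $\sqrt t$.

\begin{theorem}\label{thm:TV}
Fix $\beta>\frac12$ and put $t=n^{-2\beta}$ and $\alpha(\beta)=\frac{2\beta-1}{2\beta+2}$. Let $T\sim\alpha N$. The total variation distance between the law of $X_TB_t$ and $\nu$ tends to $1$ if $\alpha<\alpha(\beta)$. It is at most $\exp(-n^{1/20})$ for large $n$ if $\alpha>\alpha(\beta)$.
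\end{theorem}

The lower bounds use only the support of the walk. Random gates are therefore as efficient, in the exponent, as gates chosen with knowledge of the target.

\begin{corollary}\label{cor:approx}
Let $S_T$ be the set of all products of $T$ gates, let $U$ have law $\nu$, and let $T\sim\alpha N$ with $0<\alpha<1$. Then $d(U,S_T)=n^{\frac{1-4\alpha}{2(1-\alpha)}+o(1)}$ with probability tending to $1$. In particular, $(\frac14+o(1))N$ coordinate rotations are necessary and sufficient to approximate a typical rotation matrix to within any fixed error.
\end{corollary}

The exponents come from a count of information. At angular resolution $n^{-\beta}$, a step carries $\beta\log n$ nats in its angle. It carries $\log n$ nats in its edge, rather than $2\log n$, because gates on disjoint edges commute. The group has room for $(\beta-\frac12)N\log n$ nats. This count gives the lower bounds. The substance of the theorems is that almost none of the information is lost until the group is full.

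The main new technique is a way to recover recent gates from the current position. We use a smoothed Hessian $K$ of the logarithm of the density. While the law is far from uniform, $K$ has large trace. A short stretch of the walk makes $K$ close to a multiple of the identity, apart from about $n$ exceptional directions. On the other hand, a uniform angle makes the law invariant along a circle, so each recent gate supplies a direction in which $K$ vanishes. If the recent edges or angles were ambiguous, there would be too many such directions.

The comparison of entropies across scales is in the spirit of Hochman and Shmerkin \cite{HS}. Deriving tail bounds from entropy inequalities by conditioning goes back to Marton \cite{Marton}. Our count of products of gates follows Christofides \cite{Christofides}, who treated row operations over a finite field.

\subsection*{List of Notations}
\begin{itemize}
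\item $\vz_1,\dots,\vz_n$ is the standard basis, $x\wedge y=yx^T-xy^T$, and $E_e=\vz_i\wedge\vz_j$ for $e=\{i<j\}$. The $E_e$ are orthonormal and $R_e(\theta)=\exp(\theta E_e)$.
\item Densities are taken with respect to $\nu$, and $\Ent(f)=\int f\log f\,d\nu$. For a random variable, $\Ent$ refers to its density. The Fisher information is $\F(f)=\int|\nabla f|^2/f\,d\nu$.
\item $H$ and $I$ are Shannon entropy and mutual information, and $\mathsf h$ is the binary entropy function. Logarithms are natural.
\item For a bilinear form $K$ on $\g$, $\|K\|$ is the Hilbert--Schmidt norm, $K_{ee'}=K(E_e,E_{e'})$, and $K^\gamma(v,w)=K(\Ad_\gamma^{-1}v,\Ad_\gamma^{-1}w)$.
\item $L=\lceil n\log^3n\rceil$ and $b=\lceil n\log^4n\rceil$. The entropy gained in $b$ steps is $\Gamma(f)=\Ent(f)-\Ent(\mu^{*b}*f)$.
\item Throughout, $n$ is large. Constants $C$ and terms $o(1)$ may depend on the fixed parameters, but not on the densities considered.
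\end{itemize}

\section{Background on entropy and the heat flow}

Put $\partial_vu(x)=\frac{d}{d\theta}u(e^{\theta v}x)|_{\theta=0}$ and $\partial_e=\partial_{E_e}$. Let $\nabla^2u(v,w)=\partial_v\partial_wu$ and $\Delta=\sum_e\partial_e^2$. The heat semigroup is $P_tu(x)=e^{t\Delta}u(x)=\E\, u(xB_t)$, and $p_t$ is the density of $B_t$. The operator $P_t$ commutes with translations and with every $\partial_v$. Unless we say otherwise, $B_t$ is independent of all other variables.

The Ricci curvature of $G$ is $(n-2)/2$. We use the following standard consequences; see \cite{BGL}, and \cite{LiYau, Hamilton} for the dimensional and pointwise estimates.

\begin{lemma}\label{lem:heat}
Let $f$ be a probability measure on $G$ and let $t>0$.
\begin{enumerate}
\item[(a)] We have $\frac d{dt}\Ent(P_tf)=-\F(P_tf)$ and $\frac d{dt}\F(P_tf)=-2\int\|\nabla^2\log P_tf\|^2P_tf\,d\nu$. Also $\F(P_tf)\le N/2t$, and the logarithmic Sobolev inequality $\Ent\le\F/(n-2)$ holds.
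\item[(b)] We have $2t|\nabla P_tu|^2\le P_t(u^2)$ and $\E\, d(B_t,\Id)^2\le 2Nt$. If $u$ is $1$-Lipschitz, then $\Prob(|u(xB_t)-P_tu(x)|\ge r)\le2e^{-r^2/4t}$.
\item[(c)] If $f$ has a bounded density, then $t|\nabla\log P_tf|^2\le\log(\|f\|_\infty/P_tf)$. For all $x,y$ we have $p_t(x)\le2^{N/2}e^{d(x,y)^2/4t}p_{2t}(y)$.
\end{enumerate}
\end{lemma}

Part (a) gives
\begin{equation}\label{eq:entbound}
\Ent(P_tf)\le N+\frac N2\log\frac1{nt}\quad(t\le1/n),\qquad \Ent(P_1f)\le1 .
\end{equation}
A ball of radius $r\le 1$ has measure at least $(r/\operatorname{diam}G)^N$, by the Bishop--Gromov inequality. With part (c) this gives, for $n^{-C}\le t\le1$,
\begin{equation}\label{eq:sup}
\log P_tf\le C'N\log n,\qquad|\nabla\log P_tf|\le n^{C'}.
\end{equation}

If $\gamma$ is a random element of $G$ independent of $X$, then $I(\gamma;\gamma X)=\Ent(X)-\Ent(\gamma X)$. Suppose that $Y$ has density $f$, and conditional density $f^\omega$ given a variable $\omega$. The conditional expectation of $\nabla\log P_tf^\omega(YB_t)$ given $YB_t$ is $\nabla\log P_tf(YB_t)$. Hence Lemma \ref{lem:heat}(a) gives
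\begin{equation}\label{eq:debruijn}
\int_0^\infty\E\,\bigl|\nabla\log P_tf^\omega-\nabla\log P_tf\bigr|^2(YB_t)\,dt\le I(\omega;Y).
\end{equation}

Call a density $f$ \emph{regular} if $\log f$ is $n^{C_0}$-Lipschitz, where $C_0$ is a fixed constant. By \eqref{eq:sup}, smoothing for a time $t\ge n^{-C}$ produces a regular density. If $f$ is regular then so is $\mu*f$. Restricting the average which defines $\mu*f$ to one edge and a short arc of angles, we find that
\begin{equation}\label{eq:onestep}
(\mu*f)(gx)\ge n^{-C}f(x)\qquad\text{for every gate }g.
\end{equation}
If $X$ has a regular density and $\bar\gamma$ is a discrete approximation to $\gamma$ within distance $n^{-C_0}$, then $I(\gamma;\gamma X)\le H(\bar\gamma)+2$. Rounding the angles, we obtain
\begin{equation}\label{eq:cost}
I(\gamma;\gamma X)\le Ck\log n
\end{equation}
whenever $\gamma$ is a product of gates and fixed matrices in which $k\le n^2$ of the gates are random.

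Convolution by $\mu$ is an average of orthogonal projections in $L^2(G)$. Its spectral gap is $\frac{n+2}{2n(n-1)}\ge\frac1{2n}$ \cite{Maslen, CCL}. This is enough to show that $L$ steps spread a bilinear form evenly over the coordinates.

\begin{lemma}\label{lem:scramble}
Let $k\ge L$. For every bilinear form $K$ on $\g$ and every $v\in\g$,
\[
\E\max_{e,e'}\Bigl|K^{X_k}_{ee'}-\mathbf 1_{e=e'}\frac{\tr K}N\Bigr|^2\le\frac{n\log^Cn}{N^2}\|K\|^2,\qquad
\E\max_e\langle\Ad_{X_k}v,E_e\rangle^4\le\frac{\log^Cn}{N^2}|v|^4 .
\]
\end{lemma}

\begin{proof}
Let $U$ have law $\nu$. Since the adjoint representation is absolutely irreducible, the function $u(U)=K^U_{ee'}-\mathbf 1_{e=e'}\tr K/N$ has mean zero. The map $a\mapsto[a,E_e]$ is a contraction, so $|\nabla u|\le|K^U(\cdot,E_{e'})|+|K^U(E_e,\cdot)|$. Each term on the right has mean square $\|K\|^2/N$. The Poincar\'e inequality gives $\|u\|_2^2\le C\|K\|^2/(nN)$. For $u(U)=\langle\Ad_Uv,E_e\rangle$ we have $\|u\|_2^2=|v|^2/N$.

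In both cases $u$ is a polynomial of degree at most $4$ in the matrix entries. Such polynomials lie in the eigenspaces of $-\Delta$ with eigenvalue at most $4(n+2)$. Hypercontractivity therefore gives $\|u\|_m\le m^5\|u\|_2$ for $m\ge2$.

Take an even $m\asymp\log n$. The polynomials of degree at most $4m$ form a translation invariant space of dimension at most $n^{Cm}$. On this space $\|\cdot\|_\infty\le n^{Cm}\|\cdot\|_2$, so the spectral gap gives
\[
\E\, u(X_k)^m\le\|u\|_m^m+n^{Cm}e^{-L/2n}\|u\|_{2m}^m\le2\|u\|_{2m}^m.
\]
Sum over the at most $N^2$ choices of edges and take $m$th roots.
\end{proof}

Finally we define cones. Given a sequence of gates, start with a vertex or an edge and run through the gates in order. Whenever a gate touches the current set of vertices, add the gate and its endpoints. The result is the \emph{forward cone}. Reversing the order gives the \emph{backward cone}. The image of $\vz_i$ under the product is supported on the forward cone of $i$, and depends only on the angles in that cone. A cone with $s$ gates grows at the next step with probability at most $2(s+2)/(n-1)$. Hence, over $O(n)$ steps of the walk, every moment of the size of a cone is bounded.

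\section{The smoothed walk: Proof of Theorem \ref{thm:TV}}

The lower bound is proved in Appendix \ref{app:cover}. The upper bound rests on two estimates for the entropy gained in $b$ steps. The first is sharp. It applies to any law which has a substantial amount of structure at scales finer than $n^{-\beta}$.

\begin{proposition}\label{prop:fine}
Fix $\beta,\delta>0$. Let $X$ have a regular density $f$. Suppose that for some $t\le n^{-2\beta}$,
\[
\Prob\bigl(\log f(X)-(P_t\log P_tf)(X)<\delta N\log n\bigr)\le1/n.
\]
Then $\Gamma(f)\ge(1+\beta-o(1))\,b\log n$.
\end{proposition}

The second estimate removes what remains once the relative entropy is $o(N\log n)$.

\begin{proposition}\label{prop:coarse}
Let $X$ have a regular density $f$, and suppose that $\Prob(\log f(X)<\lambda)\le\frac18$.
\begin{enumerate}
\item[(i)] If $\lambda\ge N/\log^An$ for a fixed $A$, then $\Gamma(f)\ge\frac b2\min\bigl(\frac1{12}\log n,\ \frac\lambda N\log^{1/4}n\bigr)$.
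\item[(ii)] If $n^{9/10}\le\lambda\le n$, then $\Gamma(f)\ge\lambda/\log^Cn$.
\end{enumerate}
\end{proposition}

Both are proved in Section \ref{sec:gain}. To obtain tail bounds from them, we apply them to the walk conditioned on an unlikely event.

\begin{lemma}\label{lem:condition}
Let $Z_T=X_TZ_0$, with $Z_0$ independent of the gates, and let $n^{-C}\le s\le1$. Let $\cA$ be an event determined by $Z_0$ and the gates, with $\Prob(\cA)\ge\exp(-n^{1/10})$. Let $h_j$ be the density of $Z_{jb}B_s$ given $\cA$. Then
\[
\Ent(h_{j+1})\le\Ent(h_j)-\Gamma(h_j)+r_j,\qquad r_j\ge0,\qquad\sum_{j\le N/b}r_j\le n^{8/5}.
\]
\end{lemma}

\begin{proof}
Let $Q=\Prob(\,\cdot\mid\cA)$, and let $c$ be the product of the $b$ gates after time $jb$. Let $Q'$ be the law under which $Z_{jb}$ has its $Q$-marginal and $c$ is independent with law $\mu^{*b}$. Let $\eps_j$ be the relative entropy of the $Q$-law of $(Z_{jb},c)$ with respect to $Q'$. By the chain rule and convexity, $\sum\eps_j\le\log(1/\Prob(\cA))\le n^{1/10}$.

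Put $h'=\mu^{*b}*h_j$ and $V=\log h_j(Z_{jb}B_s)-\log h'(cZ_{jb}B_s)$. The relative entropy of $h_{j+1}$ with respect to $h'$ is at most $\eps_j$, so
\[
\Ent(h_{j+1})\le\eps_j+\Ent(h_j)-\E_QV.
\]
Under $Q'$ we have $\E V=\Gamma(h_j)$ and $\E e^{-V}=1$. Also $V\le Cb\log n$ by \eqref{eq:onestep}. Hence $\log\E e^{-\sigma V}\le-\sigma\Gamma(h_j)+C\sigma^2b^2\log^2n$ for $0<\sigma\le\frac12$. The variational formula for relative entropy now gives
\[
\E_QV\ge\Gamma(h_j)-\eps_j/\sigma-C\sigma b^2\log^2n .
\]
Take $\sigma=n^{-29/20}$ and sum over $j$.
\end{proof}

\begin{proof}[Deduction of the upper bound in Theorem \ref{thm:TV}]
Fix $\alpha\in(\alpha(\beta),1)$ and a small $\delta>0$ with $\alpha+200\delta\beta<1$. We show that the bound holds at time $(\alpha+200\delta\beta+o(1))N$. This suffices, since the distance is nonincreasing in time. Let $f_T$ be the density of $X_TB_t$, and put $A_T=\log f_T(X_TB_t)$, using the same $B_t$ for all $T$. By invariance of $\nu$,
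\begin{equation}\label{eq:supermart}
\E\exp(A_{T'}-A_T)=1\qquad(T\le T').
\end{equation}

\emph{Step 1.} Let $T_0=b\lfloor\alpha N/b\rfloor$. We claim that
\begin{equation}\label{eq:step1}
\Prob(A_{T_0}>4\delta\beta N\log n)\le2\exp(-\tfrac12n^{1/10}).
\end{equation}
Choose an integer $k_*$ so large that $\tau=(\beta-\frac12)/k_*$ satisfies $\alpha(1+\beta-\tau)>\beta-\frac12$. Put $\beta_k=\frac12+k\tau$ and $t_k=n^{-2\beta_k}$. For $0\le k\le k_*$ let $f_{T,k}$ be the density of $X_TB_{t_k}$, and set
\[
\psi_{T,k}=\frac{(P_{t_k}\log_+f_{T,k})(X_T)}{N\log n}\in[0,C].
\]
By Lemma \ref{lem:heat}(c) and \eqref{eq:sup}, the Lipschitz constant of $\log_+f_{T,k}$ is $O((N\log n/t_k)^{1/2})$. Lemma \ref{lem:heat}(b) then shows that, given $X_T$,
\begin{equation}\label{eq:conc}
\bigl|\log_+f_{T,k}(X_TB_{t_k})-\psi_{T,k}N\log n\bigr|\le N
\end{equation}
except with probability $e^{-n}$. Combining this with \eqref{eq:onestep} and with \eqref{eq:supermart} at the scale $t_k$, we obtain
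\begin{equation}\label{eq:lip}
|\psi_{T',k}-\psi_{T,k}|\le C|T'-T|/N+o(1)
\end{equation}
except with probability $3e^{-n}$.

By \eqref{eq:conc}, it is enough to derive a contradiction from the assumption that the event $\{\psi_{T_0,k_*}>3\delta\beta\}$ has probability at least $\exp(-\frac12n^{1/10})$. Let $\eta>0$ be small compared with $\delta\tau$. Partition this event according to the values $\lfloor\psi_{T,k}/\eta\rfloor$, for all $k$ and all $T=\lfloor i\eta N\rfloor\le N$. The number of parts is bounded, so some part $\cA$ has probability at least $\exp(-n^{1/10})$. Let $h_{j,k}$ be the density of $X_{jb}B_{t_k}$ given $\cA$, and put $d_{j,k}=\Ent(h_{j,k})/(N\log n)$.

We have $h_{j,k}\le\exp(n^{1/10})f_{jb,k}$. The set where $h_{j,k}<e^{-n}\max(1,f_{jb,k})$ has $h_{j,k}$-mass at most $2e^{-n}$. In view of \eqref{eq:conc} and \eqref{eq:lip}, with conditional probability at least $1-e^{-n/2}$,
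\begin{equation}\label{eq:flatprofile}
\frac{\log h_{j,k}(X_{jb}B_{t_k})}{N\log n}=d_{j,k}+O(\eta),\qquad\psi_{jb,k}=d_{j,k}+O(\eta).
\end{equation}
Now $h_{j,k-1}=P_{t_{k-1}-t_k}h_{j,k}$ and $\log h_{j,k-1}\le CN\log n$. So whenever $d_{j,k}-d_{j,k-1}\ge\delta\tau$, Proposition \ref{prop:fine} applies to $h_{j,k}$ with parameters $\beta_{k-1}$ and $\delta\tau/2$. Lemma \ref{lem:condition} gives numbers $r_{j,k}\ge0$, with $\sum_jr_{j,k}=o(1)$, such that $d_{j+1,k}\le d_{j,k}+r_{j,k}$ always, and
\begin{equation}\label{eq:decrease}
d_{j+1,k}\le d_{j,k}-\frac bN(1+\beta_{k-1}-o(1))+r_{j,k}\qquad\text{if }d_{j,k}-d_{j,k-1}\ge\delta\tau.
\end{equation}

For $0\le x\le\alpha$ define
\[
F_k(x)=\max\bigl\{2\delta(\beta_k-\tfrac12),\ \beta_k-\tfrac12-x(1+\beta_{k-1})\bigr\}.
\]
Since $\alpha\le1-2\delta$, we have $F_k-F_{k-1}\ge2\delta\tau$. We show by induction on $k$ that $d_{j,k}\le F_k(jb/N)+o(1)$, uniformly for $jb\le T_0$. For $k=0$, and for $j=0$, this follows from \eqref{eq:entbound}. Suppose it holds for $k-1$. At every $j$ with $d_{j,k}>F_k(jb/N)$, the condition in \eqref{eq:decrease} is satisfied, and so $d_{j,k}$ falls at least as fast as $F_k$, up to errors whose sum is $o(1)$. Summing from the last index at which $d_{j,k}\le F_k(jb/N)$, or from $0$ if there is none, completes the induction.

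By the choice of $\tau$ we get $d_{T_0/b,k_*}\le2\delta\beta+o(1)$. This contradicts \eqref{eq:flatprofile} and the definition of $\cA$, and proves \eqref{eq:step1}.

\emph{Step 2.} Let $T<T'\le N$ be multiples of $b$, and let $\Gamma_\lambda$ be one of the lower bounds in Proposition \ref{prop:coarse}. We claim that
\begin{equation}\label{eq:descent}
\Prob(A_T\le\lambda_0,\ A_{T'}>2\lambda)<\exp(-n^{1/10})\qquad\text{if}\quad T'-T>\frac{b(\lambda_0+2n^{8/5})}{\Gamma_\lambda}.
\end{equation}
Otherwise apply Lemma \ref{lem:condition} to this event, with $Z_0=B_t$. Take $s=n^{-C}$ so small that multiplication by $B_s$ changes $\log f_{jb}$ by at most $1$, with probability $1-1/n$. Let $T\le jb\le T'$. By \eqref{eq:supermart}, $A_{jb}\ge\frac32\lambda$ with conditional probability $1-o(1)$. The set where $h_j<f_{jb}/n$ has $h_j$-mass at most $1/n$. Hence $h_j$ satisfies the hypothesis of Proposition \ref{prop:coarse}. Also $\Ent(h_{T/b})\le\lambda_0+n^{1/10}$. Lemma \ref{lem:condition} then makes $\Ent(h_{T'/b})$ negative, which is impossible.

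Start from $\lambda_0=4\delta\beta N\log n$, and use \eqref{eq:descent} with part (i) and $\lambda=\lambda_0/4$ to halve the threshold repeatedly. A halving takes at most $(1+o(1))(24\lambda_0/\log n+8N/\log^{1/4}n)$ steps. After $O(\log\log n)$ halvings and at most $200\delta\beta N$ steps, the threshold is below $N/\log^An$. Now use part (ii), first with $\lambda=n$ and then with $\lambda=n^{9/10}$. If $A$ is large enough, this takes $o(N)$ steps. We reach a time $T$ with
\[
\Prob(A_T>2n^{9/10})\le3\exp(-\tfrac12n^{1/10}).
\]

\emph{Step 3.} Apart from a piece of this mass, $f_T$ is bounded by $\exp(2n^{9/10})$. By the spectral gap, a further $\lceil n^{39/20}\rceil$ steps bring the bounded part within $e^{-n^{9/10}}$ of a constant in $L^2$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm:W} and Corollary \ref{cor:approx}]
The equation $\alpha(\beta)=\alpha$ is equivalent to $1-\beta=\frac{1-4\alpha}{2(1-\alpha)}$. If $\alpha(\beta)<\alpha$, then Theorem \ref{thm:TV} and Lemma \ref{lem:heat}(b) give
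\[
\E\, d(U,S_T)\le W_1(\mu^{*T},\nu)\le W_2(\mu^{*T},\nu)\le\sqrt{2Nt}+C\sqrt n\exp(-\tfrac12n^{1/20})\le2n^{1-\beta}.
\]
If $\alpha(\beta)>\alpha$, then $d(U,S_T)\ge n^{1-\beta}$ with probability tending to $1$, by Lemma \ref{lem:cover}.
\end{proof}

\section{Entropy gain: Proof of Propositions \ref{prop:fine} and \ref{prop:coarse}}\label{sec:gain}

Throughout this section $X$ has a regular density and $Y_k=g_k\cdots g_1X$. Put $t_-=n^{-2C_0-4}$. For a regular density $f$, Jensen's inequality and Lemma \ref{lem:heat}(b) give
\begin{equation}\label{eq:tiny}
P_t\log P_tf\ge P_{2t}\log f\ge\log f-1\qquad(t\le t_-).
\end{equation}
We fix a second time $t_+\in(t_-,1]$ and put $\Lambda=\log(t_+/t_-)=O(\log n)$. For Proposition \ref{prop:fine} we take $t_+=t$, which exceeds $t_-$ by \eqref{eq:tiny}. For Proposition \ref{prop:coarse} we take $t_+=1$. All integrals in $t$ run from $t_-$ to $t_+$.

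\subsection{The smoothed Hessian}
For a random variable $Y$ with density $f$, put $u_t=\log P_tf$ and define the field of bilinear forms
\[
K_Y=-\nabla^2\int P_tu_t\,dt .
\]
We write $K_{Y|\omega}$ for the same object built from the conditional density given $\omega$. If $\gamma$ is independent of $Y$, then $K_{\gamma Y|\gamma}(\gamma Y)=K_Y(Y)^\gamma$.

\begin{lemma}\label{lem:K}
For every $w\in\g$ and every variable $\omega$,
\begin{gather}
|K_Y(\cdot,w)|^2\le\frac\Lambda2\int P_t\bigl((\partial_wu_t)^2\bigr)\,dt,\label{eq:K1}\\
\E\|K_Y(Y)\|^2\le\frac{N\Lambda^2}4,\qquad\E\|K_{Y|\omega}(Y)-K_Y(Y)\|^2\le\frac\Lambda2I(\omega;Y).\label{eq:K2}
\end{gather}
If $f$ is regular, then
\begin{equation}\label{eq:K3}
\tr K_Y\ge\tfrac12\bigl(\log f-P_{t_+}u_{t_+}-1\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $K_Y(\cdot,w)=-\int\nabla P_t\partial_wu_t\,dt$. So \eqref{eq:K1} follows from Lemma \ref{lem:heat}(b) and the Cauchy--Schwarz inequality. Summing over $w=E_e$ and using $\F(P_tf)\le N/2t$ gives the first part of \eqref{eq:K2}. The same argument, applied to the difference of the two logarithms and combined with \eqref{eq:debruijn}, gives the second part.

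Since $\partial_tu_t=\Delta u_t+|\nabla u_t|^2$, we have $\partial_t(P_tu_t)=2\Delta P_tu_t+P_t|\nabla u_t|^2\ge2\Delta P_tu_t$. Integrating and using \eqref{eq:tiny} gives \eqref{eq:K3}.
\end{proof}

From now on $\kappa=\tr K_X(X)/N$. By \eqref{eq:K2}, $\E\kappa^2\le\Lambda^2$. Under the hypothesis of Proposition \ref{prop:fine}, \eqref{eq:K3} gives
\begin{equation}\label{eq:kappa}
\Prob(\kappa<\kappa_0)\le1/n,\qquad\kappa_0=\tfrac13\delta\log n .
\end{equation}

\begin{lemma}\label{lem:iso}
Let $L\le k\le b$ and let $\omega$ be a function of $g_1,\dots,g_k$. Then
\[
K_{Y_k|\omega}(Y_k)=\kappa\langle\cdot,\cdot\rangle+\cE+\cD,
\]
where $\tr\cE=0$, $\E\max_{e,e'}\cE_{ee'}^2\le n^{-1}\log^Cn$ and $\E\|\cD\|^2\le n\log^Cn$.
\end{lemma}

\begin{proof}
Let $\cD$ be the difference between $K_{Y_k|\omega}(Y_k)$ and the form $K_X(X)^{X_k}$ obtained by revealing all $k$ gates. Bound it by \eqref{eq:K2} and \eqref{eq:cost}. Then apply Lemma \ref{lem:scramble} to $K_X(X)$, which is independent of $X_k$.
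\end{proof}

\subsection{Recovering the edges}
The next lemma shows that a recent edge can be confined to a list of $n^{1+\tau}$ candidates. The angles of the later gates need not be known.

\begin{lemma}\label{lem:edge}
Fix $0<\tau\le\frac12$. Let $L<k\le k'\le b$ with $k'-k=O(n)$. Put
\[
Y=Y_{k'},\qquad\ve=(e_{k+1},\dots,e_{k'}),\qquad v=\Ad_{g_{k'}\cdots g_{k+1}}E_{e_k}.
\]
Let $w_e=\Prob(e_k=e\mid Y,\ve)$, and let $\chi$ be the indicator of the event $\{w_{e_k}\le n^{-1-\tau}\}$. Then
\[
\E[\chi\kappa]\le\sqrt{\mathsf h(\E\chi)\,I(e_k,v;Y\mid\ve)}+n^{-\tau/4}.
\]
\end{lemma}

\begin{proof}
Put $K=K_{Y|\ve}(Y)$. We estimate $\E[\chi K(v,v)]$ in two ways.

Let $\omega=(\ve,e_k,v)$. Since $\theta_k$ is uniform, the conditional density $f^\omega$ of $Y$ is invariant under left multiplication by $e^{\theta v}$. Thus $\partial_v\log P_tf^\omega=0$. Integrating by parts conditionally on $(\omega,\chi)$,
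\begin{align*}
\E[\chi K(v,v)]&=-\int\E\bigl[\chi\,\partial_v^2\log P_tf^{\ve}(YB_t)\bigr]dt\\
&=\int\E\Bigl[\chi\Bigl(\partial_v\log\frac{P_tf^{\omega,\chi}}{P_tf^\omega}\cdot\partial_v\log\frac{P_tf^{\ve}}{P_tf^\omega}\Bigr)(YB_t)\Bigr]dt .
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{eq:debruijn}, this is at most $\sqrt{I(\chi;Y\mid\omega)\,I(\omega;Y\mid\ve)}$. Moreover $I(\chi;Y\mid\omega)\le\mathsf h(\E\chi)$.

For the second estimate, take conditional expectations given $(Y,\ve)$ in Lemma \ref{lem:iso}. This gives $K=\bar\kappa\langle\cdot,\cdot\rangle+\bar\cE+\bar\cD$, where $\bar\cE$ and $\bar\cD$ obey the same bounds as $\cE$ and $\cD$. Taking traces shows that $\E|\kappa-\bar\kappa|\le n^{-1/2}\log^Cn$.

Except with probability $n^{-10}$, the forward and backward cones of every vertex in $\ve$ have at most $\ell=n^{\tau/20}$ vertices. The exceptional event contributes a negligible amount, so we exclude it. If $e_k=\{i,j\}$, then $v$ is supported on the at most $\ell^2$ edges which join the forward cone of $i$ to that of $j$. Hence $\E|\bar\cE(v,v)|\le\ell^2n^{-1/2}\log^Cn$.

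A given edge lies in this support for at most $2\ell^2$ values of $e_k$. So the positive semidefinite form $\Sigma=\E[\chi\,v\otimes v\mid Y,\ve]$ has operator norm at most $2\ell^2n^{-1-\tau}$. Its trace is at most $1$, so $\|\Sigma\|^2\le2\ell^2n^{-1-\tau}$. Therefore
\[
|\E[\chi\bar\cD(v,v)]|=|\E\langle\bar\cD,\Sigma\rangle|\le\ell n^{-\tau/2}\log^Cn .
\]
Altogether $\E[\chi K(v,v)]\ge\E[\chi\kappa]-n^{-\tau/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coarse}(i)]
Let $I_0=\min(\frac1{12}\log n,\frac\lambda N\log^{1/4}n)$. We have $\Ent(Y_{k-1})-\Ent(Y_k)\ge I(e_k;Y_k)$, so it is enough to show that $I(e_k;Y_k)\ge I_0$ for $L<k\le b$. Suppose this fails, and apply Lemma \ref{lem:edge} with $k'=k$ and $\tau=\frac12$. With $x_e=Nw_e$ we have
\[
I(e_k;Y_k)=\frac1N\sum_e\E[x_e\log x_e-x_e+1].
\]
The summands are nonnegative, and exceed $\frac13x_e\log n$ when $w_e>n^{-3/2}$. Hence $1-\E\chi\le3I_0/\log n\le\frac14$.

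By \eqref{eq:entbound}, the positive part of $P_1\log P_1f$ has mean $O(1)$ at $X$. So does the negative part of $\log f$. Thus \eqref{eq:K3} gives $\E[\chi\kappa]\ge\lambda/4N$. But $\mathsf h(x)\le x\log(e/x)$, so
\[
\mathsf h(\E\chi)\,I(e_k;Y_k)\le\frac{CI_0^2\log\log n}{\log n}=o(\lambda^2/N^2).
\]
This contradicts Lemma \ref{lem:edge}.
\end{proof}

\subsection{Recovering the angles}
We recover the angles one digit at a time. A gate lying below a circuit of depth $D$ supplies a direction in which the Hessian vanishes. That direction depends on all the angles in its cone, and their number is exponential in $D$. If those angles were ambiguous, the Hessian would vanish on a space of large dimension for each such gate. But the $Dn$ hidden gates can account for only $O(Dn)$ dimensions in all.

\begin{lemma}\label{lem:angle}
Assume the hypothesis of Proposition \ref{prop:fine} and let $\eps>0$. There is an integer $D\ge1/\eps$ with the following property. Let $m=\lfloor n/10\rfloor$, $M=Dn$ and $L\le k\le b-m-M$. Let $\ve$ be the edges of the $m+M$ gates after time $k$, and let $\vt$ be the angles of the last $M$ of them. Then
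\[
I(\vt;Y_{k+m+M}\mid\ve)\ge(1-4\eps)\beta M\log n .
\]
\end{lemma}

\begin{proof}
Write $W=Y_k$ and $Y=Y_{k+m+M}=c\,c_0W$. Here $c_0$ is the product of the first $m$ gates and $c$ is the product of the last $M$. We use large integers $s,D,r,\ell,q$, chosen in this order.

\emph{Reduction to one digit.} Let $\rho=2\pi q^{-j}$ satisfy $n^{-\beta}\log n\le\rho\le1/\log n$. Write $\vt=\hat\vt+\rho\xi$ with $\hat\vt\in(\rho\Z)^M$ and $\xi\in[0,1)^M$. Put $\cS=(\ve,\hat\vt)$. The vector $\lfloor q\xi\rfloor$ of next digits is uniform and independent of $\cS$. There are $(\beta-o(1))\log n/\log q$ admissible values of $j$. By the chain rule it is enough to prove, uniformly in $j$, that
\begin{equation}\label{eq:digit}
H(\lfloor q\xi\rfloor\mid\cS,Y)\le3\eps M\log q .
\end{equation}

\emph{Probes.} Call an edge of $c_0$ a \emph{probe} if it is disjoint from the other $m-1$ edges of $c_0$. With probability $1-o(1)$ the probes cover at least $n/10$ vertices. For a probe $e$, let $\cC_e$ be the set of gates in its forward cone in $c$.

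Regard $\ve$ as a multigraph, and call a path \emph{monotone} if its edges occur in increasing or decreasing order of time. Let $V_e$ be the ball of radius $7r$ about $e$. Call the probe \emph{good} if
\begin{enumerate}
\item[(a)] $V_e$ spans a tree with at most $\ell$ vertices and no monotone path of length $r$; and
\item[(b)] $|\sin\hat\theta|\ge\ell^{-2}$ and $|\cos\hat\theta|\ge\ell^{-2}$ for the rounded angle of every gate in $\cC_e$.
\end{enumerate}
This property is determined by $\cS$. We claim that, for given $s$ and suitable $D,r,\ell$,
\begin{equation}\label{eq:cover}
\E\,\#\{\text{gates of $c$ lying in $\cC_e$ for fewer than $s$ good probes $e$}\}\le\eps M .
\end{equation}

Consider a gate preceded by at least $\eps M/4$ gates of $c$. Its backward cone grows with probability at least $1/n$ at each step until it has $n/2$ vertices. So for large $D$ it is large with probability close to $1$. It is independent of the edges of $c_0$, whose law is invariant under permutations. Hence it meets at least $s$ probes with probability at least $1-\eps/4$, and the gate lies in $\cC_e$ for each of these probes.

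It remains to discard the bad probes. The multigraph has bounded average degree, so balls of bounded radius have bounded expected size and are trees with probability $1-o(1)$. The expected number of trees consisting of a monotone path of length $r$, joined to a given vertex by a path of length at most $7r+1$, is at most $(CD)^{9r}/r!$. So, taking $r$ and then $\ell$ large, we make the probability that a given vertex lies in a bad probe as small as we please. Cones have bounded second moment. Hence the expected total size of the cones of bad probes can be made less than $\eps n/2$. This proves \eqref{eq:cover}.

\emph{The derivative along a cone.} Let $\hat c$ be $c$ with the angles $\hat\vt$, and let $e=\{i<i'\}$ be a good probe. Then $\Ad_cE_e=c\vz_i\wedge c\vz_{i'}$ depends only on the angles in $\cC_e$. Taylor's theorem gives
\[
v_e:=\rho^{-1}\bigl(\Ad_{\hat c^{-1}c}E_e-E_e\bigr)=J_e\xi_{\cC_e}+O_\ell(\rho),
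\]
where the linear map $J_e$ is determined by $\cS$.

Each gate of $\cC_e$ attaches a new vertex, because $V_e$ is a tree. So the angles in $\cC_e$ are polyspherical coordinates for the unit vectors $c\vz_i$ and $c\vz_{i'}$, whose supports are disjoint. The partial derivatives are therefore orthogonal. The length of each is the modulus of the coordinate entering the corresponding gate, which is a product of at most $\ell$ sines and cosines. By (b), all singular values of $J_e$ lie in $[\ell^{-2\ell},1]$.

The range $\cR_e$ of $J_e$ consists of vectors of the form $x\wedge\vz_{i'}+\vz_i\wedge y$. The probes are disjoint, so the orthogonal projections $\Pi_e$ onto the spaces $\cR_e$ satisfy
\begin{equation}\label{eq:overlap}
\sum_{e\text{ good}}\Pi_e\le2\,\Id .
\end{equation}

\emph{A direction in which the Hessian is small.} Let $a=1/\log n$, and let the $\zeta_e$ be independent standard Gaussians. Put
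\[
\gamma_0=\prod_{\text{probes }e}R_e(a\zeta_e),\qquad\gamma=\gamma_0\hat c^{-1}c\,c_0,\qquad Z=\gamma_0\hat c^{-1}Y=\gamma W .
\]
Since $Z$ is a function of $(\cS,Y)$ and independent noise, it is enough to prove \eqref{eq:digit} with $Z$ in place of $Y$. Let $K=K_{Z|\cS}(Z)$.

Fix $\cS$ and a good probe $e$. Let $\bar\xi$ be $\xi_{\cC_e}$ rounded down to a multiple of a power of $q$ of order $1/\log n$. Then $\bar\xi$ determines the digits in $\cC_e$, and $H(\bar\xi)=O(\log\log n)$. Put $w_e=J_e\bar\xi$. We claim that
\begin{equation}\label{eq:null}
\E\bigl[|K(\cdot,w_e)|^2\mid\cS\bigr]=O(\log n\log\log n).
\end{equation}

Condition also on $\bar\xi$. Let $\phi$ be the angle of the gate $e$ of $c_0$. This gate commutes with the rest of $c_0$, and $\gamma_0$ fixes $E_e$. So for a smooth function $u$,
\[
(\partial_{\Ad_{\gamma_0}v_e}u)(ZB_t)=\rho^{-1}\Bigl(\frac\partial{\partial\phi}-\frac1a\frac\partial{\partial\zeta_e}\Bigr)\bigl[u(ZB_t)\bigr].
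\]
As $\phi$ is uniform and $\zeta_e$ is Gaussian, the expectation of this is at most $\|u(ZB_t)\|_2/(a\rho)$ in modulus.

The remainder $y=w_e-\Ad_{\gamma_0}v_e$ is independent of $B_t$, and $\|y\|_2=O(1/\log n)$. By conjugation invariance, the Fisher information of $p_t$ in any unit direction is $\F(p_t)/N\le1/2t$. Integration by parts in $B_t$ therefore gives
\[
|\E\,(\partial_yu)(ZB_t)|\le\|u(ZB_t)\|_2\|y\|_2/\sqrt{2t}.
\]
Add the two bounds and take $u=\partial_{w_e}\log P_tf^{\cS,\bar\xi}$, where $f^{\cS,\bar\xi}$ is the conditional density of $Z$. For this choice $\E\,\partial_{w_e}u=-\E u^2$, so
\[
\int\E\bigl(\partial_{w_e}\log P_tf^{\cS,\bar\xi}\bigr)^2(ZB_t)\,dt\le\frac{2t_+}{(a\rho)^2}+\frac{O(\Lambda)}{\log^2n}=O(1).
\]
By \eqref{eq:debruijn}, replacing $f^{\cS,\bar\xi}$ with $f^{\cS}$ and averaging over $\bar\xi$ gives a bound $O(1+H(\bar\xi))$. Now \eqref{eq:null} follows from \eqref{eq:K1}.

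\emph{There are few such directions.} Write $K=K_W(W)^\gamma+\cD'$. Given $\cS$, the matrix $\gamma$ has at most $2M$ random angles. So \eqref{eq:K2} and \eqref{eq:cost} give
\begin{equation}\label{eq:budget}
\E\|\cD'\|^2\le C_1M\log^2n,
\end{equation}
where $C_1$ depends only on $C_0$.

By Lemma \ref{lem:iso}, $K_W(W)=\kappa\langle\cdot,\cdot\rangle+\cE+\cD$, and these forms are independent of $\ve$. By symmetry, the expected number of probes $e$ satisfying (a) for which $V_e$ contains a given pair of vertices is at most $n\ell^2/N$. Hence the squared norms of the restrictions of $\cE+\cD$ to $\so(V_e)$, summed over good probes, have expectation at most $\log^Cn$.

Call a good probe \emph{successful} if this restriction has norm at most $1$, if $\kappa\ge\kappa_0$, and if $|K(\cdot,w_e)|\le\log^{3/4}n$. By \eqref{eq:kappa} and \eqref{eq:null}, the expected number of good probes which are not successful is $o(n)$.

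Regard the restriction of $K$ to $\cR_e$ as an operator. Let $\mathcal N_e\subset\cR_e$ be spanned by its right singular vectors with singular value less than $\kappa_0/2$, and let $d_e=\dim\mathcal N_e$. This space is determined by $(\cS,Z)$.

By (a), each of $c^{\pm1}$, $\hat c^{\pm1}$, $c_0^{-1}$ and $\gamma_0^{-1}$ enlarges supports near $e$ by a distance at most $r$. Thus $\Ad_\gamma^{-1}\cR_e\subset\so(V_e)$. For a successful probe, the restriction of $K-\cD'$ to $\cR_e$ is therefore within $1$ of $\kappa\langle\cdot,\cdot\rangle$. It follows that $d_e\le16\|\Pi_e\cD'\Pi_e\|^2/\kappa_0^2$. By \eqref{eq:overlap} and \eqref{eq:budget},
\begin{equation}\label{eq:dims}
\E\sum_{e\text{ successful}}d_e\le C_2M,
\end{equation}
where $C_2$ depends only on $C_0$ and $\delta$.

\emph{Conclusion.} For a successful probe, $w_e$ is within $2\log^{3/4}n/\kappa_0=o(1)$ of $\mathcal N_e$. So $\bar\xi$ is within $1/q$ of the $d_e$-dimensional space $J_e^{-1}\mathcal N_e$. This confines the digits in $\cC_e$ to a set of at most $C_\ell q^{d_e}$ values, determined by $(\cS,Z)$. Revealing whether the probe is successful costs at most $\log2$. By \eqref{eq:dims}, the conditional entropies of the digits in $\cC_e$ given $(\cS,Z)$, summed over the good probes, are at most
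\[
C_2M\log q+n\log(2C_\ell)+o(n).
\]
Apply Shearer's inequality \cite{CGFS} to the gates covered at least $s$ times, and bound the others by \eqref{eq:cover}. We obtain
\[
H(\lfloor q\xi\rfloor\mid\cS,Z)\le\frac{C_2M\log q+n\log(2C_\ell)+o(n)}s+\eps M\log q .
\]
With $s\ge C_2/\eps$ and $q$ large, this gives \eqref{eq:digit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fine}]
Fix $0<\eps<\frac14$. Divide the steps between times $L$ and $b$ into consecutive groups of $m+M$, as in Lemma \ref{lem:angle}. The entropy gained in a group is the information which its final position $Y$ carries about its gates. This is at least $I(\ve;Y)+I(\vt;Y\mid\ve)$, and Lemma \ref{lem:angle} bounds the second term.

Expand the first term by the chain rule, conditioning each edge $e_k$ on the list $\ve'$ of later edges in the group. Apply Lemma \ref{lem:edge} with $\tau=\eps$. The vector $v$ depends only on the angles in the forward cone of $e_k$, which has bounded expected size. Conditioning on all the other gates, which are independent of these angles, and using \eqref{eq:cost}, we get $I(e_k,v;Y\mid\ve')=O(\log n)$. So $\E[\chi\kappa]=O(\sqrt{\log n})$. By \eqref{eq:kappa} and the bound $\E\kappa^2\le\Lambda^2$, it follows that $\E\chi=o(1)$.

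Since $\E[1/w_{e_k}]\le N$, Jensen's inequality gives
\[
H(e_k\mid Y,\ve')\le(1+\eps)\log n+\E\chi\cdot\log(N/\E\chi)=(1+\eps+o(1))\log n .
\]
Each edge therefore contributes at least $(1-\eps-o(1))\log n$. Summing over the groups gives $\Gamma(f)\ge(1+\beta)(1-O(\eps))\,b\log n$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Small relative entropy}

\begin{proof}[Proof of Proposition \ref{prop:coarse}(ii)]
We first reduce to a bounded density. The variable $\omega=\lfloor\log f(X)\rfloor$ takes at most $n^C$ values. So $\Gamma(f)\ge\E\,\Gamma(f^\omega)-C\log n$, where $f^\omega$ is the conditional density. With probability at least $\frac12$, $\omega$ takes a value $m\ge\lambda-1$ whose probability is at least $n^{-C-1}$. It is enough to bound $\Gamma(h)$ for the conditional density $h$ at such a value.

We have $h\le e^{2m}$. By nonnegativity of relative entropy and \eqref{eq:tiny},
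\[
\Ent(P_{t_-}h)\ge\int(P_{t_-}h)\log f\,d\nu\ge m-1 .
\]
We may assume that $\Gamma(h)\le m/2$. Let $X'$ have density $h$, let $L<k\le b$, and put $h_k=\mu^{*k}*h$. Smoothing can only reduce the entropy gain, so $\Ent(P_{t_-}h_k)\ge m/2-1$. By \eqref{eq:entbound},
\begin{equation}\label{eq:fishertotal}
\int\F(P_th_k)\,dt\ge m/3 .
\end{equation}

Fix $t$. Put $Y=X_kX'B_t$, $u=\log P_th_k$ and $w_e=\Prob(e_k=e\mid Y)$. Given $e_k$, the law of $Y$ is invariant under $R_{e_k}(\theta)$, so $\E\,\partial_{e_k}^2u(Y)=0$. On the other hand $\E\,\Delta u(Y)=-\F(P_th_k)$. Hence, for any function $\bar\kappa$ of $Y$, Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\frac{\F(P_th_k)}N=\E\sum_e\Bigl(w_e-\frac1N\Bigr)\bigl(\partial_e^2u(Y)-\bar\kappa\bigr)\le\sqrt{2\eta_k}\,\Bigl\|\max_e|\partial_e^2u(Y)-\bar\kappa|\Bigr\|_2,
\end{equation}
where $\eta_k=\Ent(h_{k-1})-\Ent(h_k)\ge I(e_k;Y)$.

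Let $u^0=\log P_th$, and let $u^1=u^0(X_k^{-1}\,\cdot\,)$ be the logarithm of the density of $Y$ given $X_k$. Differentiating the mixture gives
\[
\partial_e^2u(Y)=\E[\partial_e^2u^1(Y)\mid Y]+\Var(\partial_eu^1(Y)\mid Y).
\]
Take $\bar\kappa=\E[\Delta u^1(Y)\mid Y]/N$. By Lemma \ref{lem:scramble}, the square of the last norm in \eqref{eq:pinsker} is at most
\[
\frac{\log^Cn}{N^2}\,\E\bigl[n\|\nabla^2u^0\|^2+|\nabla u^0|^4\bigr](X'B_t).
\]
By Lemma \ref{lem:heat}(c), $t|\nabla u^0|^2\le2m-u^0$. The lower tail of $u^0(X'B_t)$ is exponential, so $\E|\nabla u^0|^4\le Cm^2/t^2$. By Lemma \ref{lem:heat}(a) and integration by parts in $t$, we have $\int t\,\E\|\nabla^2u^0\|^2dt\le\Ent(h)\le2m$.

Integrating \eqref{eq:pinsker} in $t$ and using \eqref{eq:fishertotal}, we obtain $m\le\sqrt{\eta_k}\,(\sqrt{nm}+m)\log^Cn$. Thus $\eta_k\ge\min(1,m/n)/\log^Cn$, with a larger $C$. Summing over $k$ completes the proof.
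\end{proof}

\section{Open problems}
Several questions are left open by our method.
\begin{itemize}
\item We determine the Wasserstein distance only up to a factor $n^{o(1)}$. What is the width of the cut-off window, and is there a limit profile?
\item Hough and Jiang \cite{HJ} allow an arbitrary distribution of angles in their model, whereas we use the uniform distribution in an essential way. For Kac's walk with a fixed angle outside $\frac\pi2\Z$, the count in Appendix \ref{app:cover} shows that $(\frac12-o(1))N$ steps are needed. Is there a Wasserstein cut-off at $N/2$?
\item How many steps bring the Wasserstein distance below a small fixed fraction of the diameter? Theorem \ref{thm:W} gives $o(n^2)$, and counting suggests the order $n^2/\log n$.
\end{itemize}

\appendix
\section{Bounds for covering numbers}\label{app:cover}

\begin{lemma}\label{lem:cover}
Let $\beta>\frac12$ and $T\sim\alpha N$ with $\alpha<\alpha(\beta)$. The set of points within distance $n^{1-\beta}\log n$ of $S_T$ has Haar measure $o(1)$.
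\end{lemma}

\begin{proof}
Let $m=\lceil n^\beta\rceil$, and let $\mathcal N$ be the set of products of $T$ gates with angles in $\frac{2\pi}m\Z$.

We first show that every $x\in S_T$ is within $C\sqrt T/m$ of $\mathcal N$. Round the angles independently, each to one of its two neighbours in the grid, with probabilities chosen so that the sine of the error has mean zero. Call the resulting product $\hat x$. Then $x^T\E\hat x$ is a product of $T$ contractions of the form $\Id-\delta_k\Pi_k$, where $\Pi_k$ is a projection of rank two and $0\le\delta_k\le2\pi^2/m^2$. Its trace is at least $n-4\pi^2T/m^2$. So the expected squared Frobenius distance from $x$ to $\hat x$ is at most $8\pi^2T/m^2$.

Next we count $\mathcal N$. Place each gate in the first layer after all the earlier gates with which it shares a vertex. The gates in a layer are disjoint, and the product is determined by the layers. The edges of the first layer can be chosen in at most $n^n$ ways. Each later gate shares a vertex with the preceding layer; choose one such vertex as its anchor. Two bits for each gate record which of its endpoints are anchors for the next layer. It remains to specify the second endpoint of each anchored gate, and all the angles. Hence $|\mathcal N|\le n^n(4nm)^T$.

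The volume of $G$ is the product of the volumes of the spheres $S^1,\dots,S^{n-1}$, which is at least $(C\sqrt n)^{-N}$. By Bishop's inequality a ball of radius $r$ has volume at most $(Cr/n)^N$, and so has Haar measure at most $(Cr/\sqrt n)^N$. With $r=2n^{1-\beta}\log n$, the set in the lemma has measure at most
\[
|\mathcal N|\,(Cr/\sqrt n)^N=\exp\Bigl(N\log n\,\bigl[\alpha(1+\beta)-(\beta-\tfrac12)+o(1)\bigr]\Bigr)=o(1).\qedhere
\]
\end{proof}

By Lemma \ref{lem:heat}(b), $X_TB_t$ lies in this set with probability tending to $1$ when $t=n^{-2\beta}$. This proves the lower bound in Theorem \ref{thm:TV}.

\begin{thebibliography}{99}
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{CCL} E. Carlen, M. C. Carvalho and M. Loss, Determination of the spectral gap for Kac's master equation and related stochastic evolution, \emph{Acta Math.} 191 (2003), 1--54.
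\bibitem{Christofides} D. Christofides, The asymptotic complexity of matrix reduction over finite fields, arXiv:1406.5826.
\bibitem{CGFS} F. Chung, R. Graham, P. Frankl and J. Shearer, Some intersection theorems for ordered sets and graphs, \emph{J. Combin. Theory Ser. A} 43 (1986), 23--37.
\bibitem{DSC} P. Diaconis and L. Saloff-Coste, Bounds for Kac's master equation, \emph{Comm. Math. Phys.} 209 (2000), 729--755.
\bibitem{Hamilton} R. Hamilton, A matrix Harnack estimate for the heat equation, \emph{Comm. Anal. Geom.} 1 (1993), 113--126.
\bibitem{Hastings} W. K. Hastings, Monte Carlo sampling methods using Markov chains and their applications, \emph{Biometrika} 57 (1970), 97--109.
\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.
\bibitem{HJ} B. Hough and Y. Jiang, Cut-off phenomenon in the uniform plane Kac walk, \emph{Ann. Probab.} 45 (2017); arXiv:1211.2031.
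\bibitem{JM} V. Jain and C. Mizgerd, Total variation cutoff for Kac's walk on the sphere, arXiv:2607.13401.
\bibitem{Janvresse} \'E. Janvresse, Spectral gap for Kac's model of Boltzmann equation, \emph{Ann. Probab.} 29 (2001), 288--304.
\bibitem{Jiang17} Y. Jiang, Kac's random walk on the special orthogonal group mixes in polynomial time, \emph{Proc. Amer. Math. Soc.} 145 (2017).
\bibitem{Jiang26} Y. Jiang, Resolvent characteristics and quadratic mixing of Kac's walk on $SO(n)$, arXiv:2609.08018.
\bibitem{Kac} M. Kac, Foundations of kinetic theory, \emph{Proc. Third Berkeley Symposium}, vol. III, 1956, 171--197.
\bibitem{LiYau} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} 156 (1986), 153--201.
\bibitem{Liu} T. Liu, Kac's walk on rotation matrices mixes in $\Theta(n^2)$ steps: a proof discovered with AI, arXiv:2608.29403.
\bibitem{Marton} K. Marton, A simple proof of the blowing-up lemma, \emph{IEEE Trans. Inform. Theory} 32 (1986), 445--446.
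\bibitem{Maslen} D. Maslen, The eigenvalues of Kac's master equation, \emph{Math. Z.} 243 (2003), 291--331.
\bibitem{Oliveira} R. I. Oliveira, On the convergence to equilibrium of Kac's random walk on matrices, \emph{Ann. Appl. Probab.} 19 (2009), 1200--1231.
\bibitem{PakSidenko} I. Pak and S. Sidenko, Convergence of Kac's random walk, preprint, 2007.
\bibitem{PS18} N. Pillai and A. Smith, On the mixing time of Kac's walk and other high-dimensional Gibbs samplers with constraints, \emph{Ann. Probab.} 46 (2018), 2345--2399.
\bibitem{PS26} N. Pillai and A. Smith, Kac's walk on rotation matrices mixes in $n^2\log n$ steps, arXiv:2604.23828.
\bibitem{PSV} N. Pillai, A. Smith and V. Vaikuntanathan, On the pseudo-mixing of Kac's walk, arXiv:2608.17374.
\bibitem{Rosenthal} J. Rosenthal, Random rotations: characters and random walks on $SO(N)$, \emph{Ann. Probab.} 22 (1994), 398--423.
\end{thebibliography}

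\end{document}
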